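# Non-adaptive Unateness Testing Takes $\widetilde\Theta(d^{3/4})$ Queries, via Directed Isoperimetry on the Hypergrid

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Boolean function is unate if it is non-decreasing or non-increasing in each coordinate. On the hypercube $\{0,1\}^d$, testing unateness takes $\widetilde\Theta(d^{2/3})$ adaptive queries (Chen–Waingarten–Xie, STOC 2017; Chen–Waingarten, STOC 2019). It takes $\widetilde\Theta(d)$ non-adaptive queries if the error must be one-sided. For general non-adaptive testers, the complexity was only known to lie between these two bounds.

We show that it is $\widetilde\Theta(d^{3/4})$. With distance parameter $\varepsilon$, we prove matching upper and lower bounds of $\min\{d^{3/4}\varepsilon^{-3/2},\ d\varepsilon^{-1}\}$, up to $\mathrm{poly}\log(d/\varepsilon)$ factors. The tester works on every hypergrid $[n]^d$, and its cost does not depend on $n$. Its analysis rests on the robust directed Talagrand inequality of Black, Chakrabarty and Seshadhri, and on a Shellsort variant of their multi-scale sorting argument.

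## 1 Introduction

Let $f:[n]^d\to\{0,1\}$, where $[n]=\{1,\dots,n\}$. The case $n=2$ is the hypercube. An *orientation* is a vector $s\in\{\pm1\}^d$. The function is *$s$-monotone* if it is non-decreasing in the coordinates with $s_i=1$ and non-increasing in the others. It is *unate* if it is $s$-monotone for some $s$.

Write $\Delta(f,g)$ for the fraction of points where $f$ and $g$ differ, and $\mathrm{dist}_s(f)$ for the distance from $f$ to the nearest $s$-monotone function. We call $f$ *$\varepsilon$-far from unate* if $\mathrm{dist}_s(f)\ge\varepsilon$ for all $s$. A tester must accept unate functions and reject $\varepsilon$-far functions, each with probability at least $2/3$. It is *non-adaptive* if it chooses all its queries in advance, and *one-sided* if it never rejects a unate function.

Goldreich, Goldwasser, Lehman, Ron and Samorodnitsky [GGLRS00] introduced this problem together with monotonicity testing. For monotonicity on the hypercube, the exponent of $d$ is now known to be $1/2$, whether or not the tester is adaptive or one-sided [KMS18, CCCPS25]. For unateness the model matters, and one of the four cases has remained open.

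| | One-sided | Two-sided |
|---|---|---|
| Adaptive | $\widetilde\Theta(d^{2/3})$ [CWX17a, CW19] | $\widetilde\Theta(d^{2/3})$ [CWX17a, CW19] |
| Non-adaptive | $\widetilde\Theta(d)$ [CS16, CWX17a, BCPRS17b] | between $\widetilde\Omega(d^{2/3})$ and $\widetilde O(d)$ |

*Table 1: Earlier bounds for unateness testing on the hypercube, for constant $\varepsilon$.*

> *How many non-adaptive queries does it take to test unateness?*

**Robust directed isoperimetry.** A function far from monotone has many violating pairs. A *robust* directed Talagrand inequality lets an adversary charge each such pair to either endpoint. It asserts that the square root of the number of dimensions in which a point is charged is still large on average. Khot, Minzer and Safra [KMS18] proved this for the hypercube. Black, Chakrabarty and Seshadhri [BCS23a] proved it for hypergrids, by tracking the function through sorting operations. We use their inequality, and their idea of sorting scale by scale, to answer the question above.

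### 1.1 Main results

Throughout, $0<\varepsilon<1$ and
$$m=\max\{1,\varepsilon\sqrt d\},\qquad Q=\frac{d}{\varepsilon\sqrt m}=\min\Big\{\frac{d^{3/4}}{\varepsilon^{3/2}},\frac d\varepsilon\Big\},\qquad \Lambda=\log_2\frac{4d}{\varepsilon}.$$

**Theorem 1.1.** *For all $n$, $d$ and $\varepsilon$, there is a non-adaptive unateness tester for functions $f:[n]^d\to\{0,1\}$ that makes $O(Q\Lambda^{13})$ queries.*

**Theorem 1.2.** *There is a constant $\varepsilon_0>0$ such that the following holds for all sufficiently large $d$, all even $n$, and all $2^{-d/2}\le\varepsilon\le\varepsilon_0$. Every non-adaptive unateness tester for functions $f:[n]^d\to\{0,1\}$ makes $\Omega(Q/\sqrt{\log d})$ queries.*

So the missing entry of Table 1 is $\widetilde\Theta(d^{3/4})$. Two-sided error saves a polynomial factor for non-adaptive testers, and adaptivity saves another. For $d^{-1/2}\ll\varepsilon\ll d^{-1/6}$, Theorem 1.1 also improves on the known adaptive bounds, $\widetilde O(d^{2/3}/\varepsilon^2)$ [CW19] and $O(d/\varepsilon)$ [BCPRS17a].

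One more round of queries removes the two-sided error.

**Corollary 1.3.** *There is a one-sided unateness tester on $[n]^d$ that makes $O(Q\Lambda^{13})$ queries in two rounds.*

### 1.2 Challenges

**Challenge #1, naming a coordinate.** To refute unateness we must see the *same* coordinate act in both directions. Fast monotonicity testers compare points that differ in many coordinates, so they do not learn which one changed the value. The sublinear testers of [CWX17b, CW19] find it by an adaptive search.

**Challenge #2, unknown orientation and scales.** The increasing and decreasing behaviour of one coordinate may occur in different parts of the domain. The two may also be visible at very different distances. The queries must cover all these possibilities at once.

**Challenge #3, long sides.** The isoperimetric inequality of [BCS23a] depends only logarithmically on $n$. However, it may supply just one violating partner on a line, and finding that partner costs a factor of $n$.

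### 1.3 Main ideas

**Subcube correlations.** We sample $O(\Lambda)$ points from a random subcube and estimate the correlation of $f$ with all its free coordinates at once. A large correlation names a coordinate and a sign, although we never query an edge that witnesses them. This is where two-sided error helps.

**Choosing the orientation and the charging.** A sensitive pair produces a large correlation if both its endpoints are stable under noise. We define the *yield* of a coordinate and a sign to measure how cheaply that sign can be observed. We orient each coordinate so that its lower-yield sign is the violating one, and we charge each violation to its less stable endpoint. The robust inequality then shows that even the lower yields have a large sum.

**A birthday collision.** For constant $\varepsilon$, the hardest case is roughly the following. Subcubes can have $\sqrt d$ free coordinates, and each subcube reveals a sign with probability $1/\sqrt d$. If they all use the same $\sqrt d$ coordinates, then $d^{1/4}$ revealed signs give a collision. The cost is $d^{3/4}$. Our lower bound shows that no non-adaptive strategy does better.

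**Sorting with short chains.** We sort the hypergrid in polylogarithmically many stages, each acting inside boxes of logarithmic side length. Sorting never increases Hamming distance. Hence $f$ itself must be far from monotone on the boxes of some stage, and on those boxes the loss in Challenge #3 is harmless. This step is unnecessary on the hypercube, where the inequality of [KMS18] suffices.

### 1.4 Related work

The first unateness tester made $O(d^{3/2}/\varepsilon)$ queries [GGLRS00]. Near-linear testers were given in [KS16, CS16, BCPRS17a]. The last of these also treats hypergrids and real values, with $O(\frac d\varepsilon(\log\frac d\varepsilon+\log n))$ non-adaptive queries. Unateness of distributions, a different problem, is studied in [LNQR26].

The closest work is by Chen, Waingarten and Xie. In [CWX17b] they gave an adaptive $\widetilde O(d^{3/4}/\varepsilon^2)$-query tester for the hypercube. From it we borrow the birthday collision within a fixed set of coordinates and the choice of orientation by the weaker sign. Our subcube probe is a non-adaptive relative of their edge search. Our notion of stability follows the persistence argument of [KMS18].

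Our hard instances are those of [CWX17a], which build on Talagrand's random DNFs [Tal96, BB16]. We narrow and dilute them to handle small $\varepsilon$, and we give a sharper analysis for non-adaptive queries.

Other treatments of long sides in monotonicity testing use embeddings into hypercubes [BKKM23] or a direct analysis of random walks [BCS23b]. We shorten the sides first, starting from the domain reduction theorem of [BCS20].

## 2 Preliminaries

A *grid* is a set $[L_1]\times\dots\times[L_d]$ with the uniform measure. Let $g$ be a Boolean function on a grid. Two points form a *sensitive $i$-pair* if they differ only in coordinate $i$ and have different values. The *sign* of the pair is $+1$ if the point with the larger coordinate has value $1$, and $-1$ otherwise. A sensitive $i$-pair of sign $-s_i$ is an *$s$-violation*.

A *box* $B$ is a grid together with non-decreasing maps $[L_i]\to[n]$. We write $f_B$ for the pullback of $f$ to $B$. A query to $f_B$ is a query to $f$. A sensitive $i$-pair of $f_B$ gives a sensitive $i$-pair of $f$ with the same sign.

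Fix $s$. *Sorting dimension $i$* rearranges the values on each line in that dimension, increasingly if $s_i=1$ and decreasingly otherwise.

**Fact 2.1** ([DGLRRS99]; [BCS23a, Section 2]).

1. *Sorting a line preserves pointwise inequalities between functions and does not increase their Hamming distance.*
2. *Sorting dimensions $1,\dots,d$ in turn produces an $s$-monotone function within distance $2\,\mathrm{dist}_s(g)$ of $g$.*

The first part holds because a sorted line is determined by its number of ones. The second follows from the first, since sorting fixes the nearest $s$-monotone function. Neither part needs equal side lengths.

**Theorem 2.2** (Domain reduction [BCS20]). *There is a constant $C$ such that the following holds for $k\ge(Cd/\varepsilon)^7$. In each dimension, draw $k$ independent uniform elements of $[n]$ and list them in order. Let $T$ be the resulting box. If $\mathrm{dist}_s(f)\ge\varepsilon$, then $\mathbf E_T\,\mathrm{dist}_s(f_T)\ge\varepsilon/2$.*

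This is stated in [BCS20] for the standard orientation. The other orientations follow by reflection.

### 2.1 The robust inequality on boxes

A *charging* assigns each $s$-violation to one of its two endpoints. Let $\Phi(x)$ be the number of dimensions in which some violation is charged to $x$. This is the colorful thresholded influence of [BCS23a], where the color of a pair is the function value at its charged endpoint.

**Theorem 2.3** ([BCS23a, Theorem 1.4]). *For every $g:[N]^d\to\{0,1\}$, every orientation $s$ and every charging,*
$$\mathbf E_x\sqrt{\Phi(x)}=\Omega\big(\mathrm{dist}_s(g)/\log N\big).$$

**Corollary 2.4.** *On any grid with sides at most $L$, we have $\mathbf E_x\sqrt{\Phi(x)}=\Omega\big(\mathrm{dist}_s(g)/\log(2Ld)\big)$.*

*Proof.* Let $N$ be a power of two in $[4Ld,8Ld)$. Choose non-decreasing maps $\phi_i:[N]\to[L_i]$ whose fibers differ in size by at most one, and let $\phi$ be their product. The image of the uniform measure under $\phi$ has density within $(1\pm\frac1{4d})^d\subseteq[\frac34,\frac43]$.

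Lift the function and the charging through $\phi$. A point $z$ is then charged in at most $\Phi(\phi(z))$ dimensions. Take the $s$-monotone function nearest to $g\circ\phi$, and restrict it to one random representative of each fiber of each $\phi_i$. Averaging over the representatives gives $\mathrm{dist}_s(g)\le\frac43\mathrm{dist}_s(g\circ\phi)$. Now apply Theorem 2.3 to $g\circ\phi$. ∎

## 3 Shellsort and Reduction to Short Boxes

**Theorem 3.1.** *There is a distribution $\mathcal B$ on boxes with sides at most $L=O(\Lambda)$, depending only on $n,d,\varepsilon$, with the following property. For every $f$ and $s$ with $\mathrm{dist}_s(f)\ge\varepsilon$,*
$$\mathbf E_{B\sim\mathcal B}\,\mathrm{dist}_s(f_B)=\Omega(\varepsilon/\Lambda^2).$$

Let $\mathcal P$ be a partition of $[k]$, whose parts we call *chains*. Products of chains partition $[k]^d$ into boxes. Given $s$, let $A_{\mathcal P}$ be the operator that sorts dimensions $1,\dots,d$ in turn inside each of these boxes.

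**Lemma 3.2.** *Let $k\ge2$ and $\ell=\lceil\log_2k\rceil$. There are partitions $\mathcal P_1,\dots,\mathcal P_M$ of $[k]$, with $M\le2\ell^2$ and all chains of size at most $8\ell$, such that $A_{\mathcal P_M}\cdots A_{\mathcal P_1}g$ is $s$-monotone for every $s$ and every $g:[k]^d\to\{0,1\}$.*

*Proof.* Let $R$ be a set of pairs $p<q$ in $[k]$. Dimension $i$ *respects* $R$ if every line $u$ in that dimension satisfies $s_i(u(q)-u(p))\ge0$ for all $(p,q)\in R$. Call $R$ *closed* if $(p,q)\in R$ implies $(p',q')\in R$ for all $p'\le p$ and $q'\ge q$. We use three facts. We argue for $s_i=1$; for $s_i=-1$, replace $u$ by $1-u$.

(i) *If dimension $i$ respects $R$, it still does after we sort chains in another dimension.* Each pair in $R$ is a pointwise inequality between two parallel slices. The sort acts on both slices in the same way, so Fact 2.1 applies.

(ii) *If $R$ is closed and dimension $i$ respects it, it still does after we sort chains in dimension $i$.* The condition says that $\max_{p'\le p}u(p')\le\min_{q'\ge q}u(q')$ for all $(p,q)\in R$. Sorting a chain cannot raise a prefix maximum or lower a suffix minimum.

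(iii) *An $h$-ordered array remains $h$-ordered after each residue class modulo $h'$ is sorted.* Here $h$-ordered means that $u(p)\le u(p+h)$ whenever both positions exist. This is the classical Shellsort lemma ([GK72]; [Knu98, Section 5.2.1, Theorem K]).

Let $R_D=\{(p,q):q-p\ge D\}$, which is closed. The set $R_{2^\ell}$ is empty, and respecting $R_1$ in all dimensions means being $s$-monotone. For $D=2^{\ell-1},\dots,2,1$, we pass from $R_{2D}$ to $R_D$ using at most $2\ell$ partitions.

Put $h=\max\{1,\lfloor D/\ell\rfloor\}$ and take the set of increments
$$H=\{h\}\cup\{h+2^j: j\ge0,\ 2^j<h\}.$$
Then $|H|\le\ell$. Every integer $z\ge D$ is a sum of elements of $H$. This is clear if $h=1$. Otherwise $z=ah+e$ with $a\ge\ell$ and $0\le e<h$, and $e$ is a sum of at most $\ell$ powers of two, each smaller than $h$.

Let $\mathcal W_1$ cut $[k]$ into intervals after each multiple of $4D$. Let $\mathcal W_2$ cut it after each odd multiple of $2D$. The *phase* for $\mathcal W_j$ has one partition for each $h'\in H$, whose chains are the residue classes modulo $h'$ inside each interval of $\mathcal W_j$. Since $h'\ge D/(2\ell)$, these chains have size at most $8\ell$.

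By (i) and (iii), after this phase every line is $h'$-ordered inside every interval of $\mathcal W_j$, for all $h'\in H$. So every dimension respects the pairs of $R_D$ that lie in one interval of $\mathcal W_j$.

Suppose all dimensions respect $R_{2D}$, and run the phase for $\mathcal W_1$. By (i) and (ii), they still respect $R_{2D}$. Consider the closed set
$$R'=R_{2D}\cup\{(p,q)\in R_D:\ p,q\text{ lie in different intervals of }\mathcal W_2\}.$$
A pair in $R'\setminus R_{2D}$ straddles a cut of $\mathcal W_2$ and has $q-p<2D$. It therefore lies in one interval of $\mathcal W_1$. So all dimensions now respect $R'$.

Next run the phase for $\mathcal W_2$. It preserves $R'$, by (i) and (ii), and it supplies all remaining pairs of $R_D$. ∎

*Proof of Theorem 3.1.* Draw $T$ as in Theorem 2.2, with $k=\mathrm{poly}(d/\varepsilon)$, so that $\ell=O(\Lambda)$. Draw a uniform $t\in[M]$ and a uniform point of $T$. Let $B$ be the product of chains of $\mathcal P_t$ that contains this point.

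Write $g=f_T$ and $A_t=A_{\mathcal P_t}$. Since $A_t$ does not increase distances, every function $g'$ satisfies
$$\Delta(g,A_tg')\le\Delta(g,A_tg)+\Delta(g,g').$$
Iterating this bound, and then applying Fact 2.1 in each box, gives
$$\mathrm{dist}_s(g)\le\Delta(g,A_M\cdots A_1g)\le\sum_{t=1}^M\Delta(g,A_tg)\le2M\,\mathbf E[\mathrm{dist}_s(f_B)\mid T].$$
Take expectations over $T$. ∎

## 4 Connecting Yields with the Distance to Unateness

In this section and the next, $B\sim\mathcal B$, and $x,x'$ are independent uniform points of $B$. For $R\subseteq[d]$, the point $x^R$ takes its coordinates in $R$ from $x'$ and the others from $x$. A *$p$-random* set contains each element independently with probability $p$.

For $K\subseteq[d]$, define $g_K:\{0,1\}^K\to\{0,1\}$ by restricting $f_B$ to the points $x^R$ with $R\subseteq K$. The bit $z_i=1$ selects $\max(x_i,x'_i)$, and $z_i=0$ selects $\min(x_i,x'_i)$. For $i\in K$, let
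$$\theta_i=\mathbf E_z[g_K\mid z_i=1]-\mathbf E_z[g_K\mid z_i=0].$$
These are the degree-one Fourier coefficients of $2g_K-1$, so
$$\sum_{i\in K}\theta_i^2\le1.\tag{1}$$

Set $\gamma=2^{-12}$, and let $p_0$ be the largest power of two that is at most $\gamma/d$. The *levels* are the numbers $2^jp_0$ with $0\le j\le\log_2m$. The top level $p_*$ satisfies $\gamma m/(4d)<p_*\le\gamma m/d$.

**Definition 4.1 (Stability).** Let $\eta_p(x)=\Pr_{R,x'}[f_B(x^R)\ne f_B(x)]$, where $R$ is $(p/2)$-random. For a level $p$, the point $x\in B$ is *$p$-stable* if $\eta_{p'}(x)\le\gamma$ for all levels $p'\le p$. Let $\lambda(x)$ be the largest such level.

Every point is $p_0$-stable, because at that level $R$ is nonempty with probability at most $\gamma$.

Let $I=\sum_i\Pr[f_B(x)\ne f_B(x^{\{i\}})]$. Changing the coordinates of $R$ one at a time shows that $\mathbf E\,\eta_p(x)\le pI/2$. Markov's inequality and a sum over levels give
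$$\Pr_{B,x}[\lambda(x)<p]\le pI/\gamma.\tag{2}$$

**Definition 4.2 (Yield).** For $\sigma\in\{\pm1\}$, let $\omega_i^\sigma(p)$ be the probability that $x$ and $x^{\{i\}}$ form a sensitive pair of sign $\sigma$ and are both $p$-stable. Put
$$y_i^\sigma=\max_{\text{levels }p}\ p\,\omega_i^\sigma(p),\qquad y_i=\min\{y_i^{+},y_i^{-}\}.$$

**Lemma 4.3.** *If $f$ is $\varepsilon$-far from unate, then $\sum_iy_i=\Omega\big(\varepsilon m/(d\Lambda^9)\big)$.*

*Proof.* **Case 1, $I>2\sqrt d$.** Write $\omega_i^\pm=\omega_i^\pm(p_0)$, so that $I=\sum_i(\omega_i^++\omega_i^-)$. Take $K=[d]$. Given $B$ and the unordered pairs $\{x_j,x'_j\}$, the point $x$ is a uniform corner of the subcube. Hence $\omega_i^+-\omega_i^-=\mathbf E\,\theta_i$.

By (1) and Cauchy–Schwarz, $\sum_i|\omega_i^+-\omega_i^-|\le\sqrt d$. Therefore
$$\sum_iy_i\ge p_0\sum_i\min\{\omega_i^+,\omega_i^-\}\ge p_0\,\frac{I-\sqrt d}{2}=\Omega(1/\sqrt d).$$
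This suffices, since $\varepsilon m\le\sqrt d$.

**Case 2, $I\le2\sqrt d$.** Choose $s$ so that $y_i=y_i^{-s_i}$ for every $i$. In each box, charge every $s$-violation to the endpoint with smaller $\lambda$, breaking ties arbitrarily. Since $\mathrm{dist}_s(f)\ge\varepsilon$, Theorem 3.1 and Corollary 2.4 give
$$\mathbf E_{B,x}\sqrt{\Phi(x)}=\Omega(\varepsilon/\Lambda^3).$$
There are $O(\Lambda)$ levels. So for some level $p$,
$$\delta:=\mathbf E\big[\sqrt{\Phi(x)}\,\mathbf 1_{\lambda(x)=p}\big]=\Omega(\varepsilon/\Lambda^4).$$

Suppose $\lambda(x)=p$ and $x$ is charged in dimension $i$. The other endpoint of the charged pair is also $p$-stable, and it equals $x^{\{i\}}$ with probability at least $1/L$. Thus
$$\sum_iy_i\ge p\sum_i\omega_i^{-s_i}(p)\ge\frac pL\,\mathbf E\big[\Phi(x)\mathbf 1_{\lambda(x)=p}\big].\tag{3}$$

If $p=p_*$, we use $\Phi\ge\sqrt\Phi$. The right side of (3) is then at least $p_*\delta/L=\Omega(\varepsilon m/(d\Lambda^5))$.

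If $p<p_*$, there are at least two levels, so $m=\varepsilon\sqrt d$. Applying (2) at level $2p$ gives $\Pr[\lambda(x)=p]=O(p\sqrt d)$. By Cauchy–Schwarz, the right side of (3) is at least
$$\frac{p\,\delta^2}{L\Pr[\lambda(x)=p]}=\Omega\Big(\frac{\varepsilon^2}{\sqrt d\,\Lambda^9}\Big)=\Omega\Big(\frac{\varepsilon m}{d\Lambda^9}\Big).\qquad∎$$

## 5 The Tester and its Analysis: Proof of Theorem 1.1

Let $q=C_1Q\Lambda^{10}$ and $t=\lceil C_2\Lambda\rceil$. Here $C_1$ is a large constant, and $C_2$ is large in terms of $C_1$.

> **Probe$(K)$.**
> 1. Draw fresh $B,x,x'$, and query $g_K$ at $t$ independent uniform points $z$.
> 2. For each $i\in K$, let $\tilde\theta_i$ be the sample mean of $(2g_K(z)-1)(2z_i-1)$.
> 3. Report every pair $(i,\sigma)$ with $\sigma\tilde\theta_i\ge1/2$.
>
> **Tester.**
> 1. For each power of two $\alpha\in[p_*,1]$, perform 1000 independent trials of the following.
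>    - Draw an $\alpha$-random set $S\subseteq[d]$.
>    - For each level $p$, run a $\mathrm{Poisson}(q)$ number of probes. Each uses its own $(p/\alpha)$-random subset $K\subseteq S$.
> 2. Reject if some coordinate is reported with both signs. Otherwise accept.

No query depends on an answer. The expected number of probes is $O(q\Lambda^2)$. If the number drawn exceeds 100 times its expectation, the tester accepts without making any query. This happens with probability at most $0.01$, and it caps the cost at $O(Q\Lambda^{13})$.

Call a probe *accurate* if $|\tilde\theta_i-\theta_i|\le1/4$ for all $i\in K$. By Hoeffding's inequality, a probe is inaccurate with probability at most $2de^{-t/32}$. So all probes are accurate with probability at least $0.99$.

If $f$ is $s$-monotone, then always $s_i\theta_i\ge0$, and accurate probes only report pairs $(i,s_i)$. Hence unate functions are accepted with probability at least $0.99$.

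### 5.1 Capturing a sign

A probe *captures* $(i,\sigma)$ if $i\in K$ and $\sigma\theta_i\ge3/4$. An accurate probe reports what it captures. By (1), a probe captures at most one pair.

Fix $\alpha$. Call $i\in S$ *good* if, for each sign $\sigma$, there is a level at which a probe captures $(i,\sigma)$ with probability at least $y_i/(2\alpha)$, conditioned on $S$.

**Lemma 5.1.** *For every $i$, we have $\Pr[i\text{ is not good}\mid i\in S]\le1/64$.*

*Proof.* Fix $\sigma$, and let $p$ be a level attaining $y_i^\sigma$. Let $E$ be the event in Definition 4.2. It has probability $\omega=\omega_i^\sigma(p)$ and depends only on $B$, $x$ and $x'_i$. We may assume $\omega>0$.

Condition on $i\in K$ and on an outcome of $(B,x,x'_i)$ in $E$. Averaged over $S$, the set $K\setminus\{i\}$ is $p$-random. A uniform subset $R$ of it is therefore a $(p/2)$-random subset of $[d]\setminus\{i\}$.

The quantity $1-\sigma\theta_i$ is a sum of two probabilities, one for each of $x$ and $x^{\{i\}}$. Each is the probability over $R$ that this point changes value when its coordinates in $R$ are replaced by those of $x'$. By stability, each has expectation at most $\gamma/(1-p/2)\le2\gamma$. Markov's inequality shows that the capture fails with probability at most $16\gamma$.

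Now let $F(S)=\Pr[E\text{ holds and the capture fails}\mid S,\ i\in K]$. We have shown that $\mathbf E[F(S)\mid i\in S]\le16\gamma\omega$. So, given $i\in S$, we have $F(S)\le\omega/2$ except with probability $32\gamma=1/128$. For such $S$, the capture probability is at least
$$\frac p\alpha\cdot\frac\omega2=\frac{y_i^\sigma}{2\alpha}\ge\frac{y_i}{2\alpha}.$$
A union bound over the two signs completes the proof. ∎

### 5.2 Finding a collision

Let $f$ be $\varepsilon$-far from unate, and list the yields as $y_{(1)}\ge\dots\ge y_{(d)}$. Since $\sum_ry_{(r)}\le(1+\ln d)\max_r r\,y_{(r)}$, Lemma 4.3 provides a number $y$ and a set $G$ of $r$ coordinates such that
$$y_i\ge y\ \text{ for all }i\in G,\qquad ry=\Omega\big(\varepsilon m/(d\Lambda^{10})\big).$$
For large enough $C_1$, this gives $(qry)^2\ge8m$.

Let $\alpha$ be the smallest power of two that is at least $\max\{p_*,1/r\}$. Then $1\le\alpha r\le2m$. Consider one trial with this $\alpha$.

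The variable $|S\cap G|$ is binomial with mean $\alpha r\ge1$. By the Paley–Zygmund inequality, it is at least $\alpha r/2$ with probability at least $1/8$. By Lemma 5.1 and Markov's inequality, the probability that $\alpha r/4$ or more of its elements are not good is at most $1/16$. So with probability at least $1/16$, the set $S$ contains at least $\alpha r/4$ good elements of $G$. Fix such an $S$.

The numbers of probes are Poisson, and each probe captures at most one pair. Hence the capture counts of the different pairs $(i,\sigma)$ are independent Poisson variables. For a good $i\in G$, both counts have mean at least $\mu=qy/(2\alpha)$. Both are therefore positive with probability at least $(1-e^{-\mu})^2\ge\min\{1,\mu^2\}/4$.

Next,
$$\alpha r\mu^2=\frac{(qry)^2}{4\alpha r}\ge1\qquad\text{and}\qquad\alpha r\ge1.$$
So some coordinate is captured with both signs with probability at least
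$$1-\exp\Big(-\frac{\alpha r}{16}\min\{1,\mu^2\}\Big)\ge1-e^{-1/16}\ge\frac1{17}.$$

Each trial thus succeeds with probability at least $1/272$, and all 1000 trials fail with probability below $0.03$. Allowing for inaccurate probes and the cap, the tester rejects with probability at least $0.95$. This proves Theorem 1.1. ∎

*Proof of Corollary 1.3.* Run the tester. If two probes report $(i,+1)$ and $(i,-1)$, query 20 uniform $i$-edges from each of their subcubes. Reject only if this exhibits sensitive $i$-pairs of both signs, which a unate function cannot have.

If the two probes are accurate, at least a quarter of the $i$-edges in each subcube are sensitive with the reported sign. The second round then fails with probability at most $2(3/4)^{20}<0.01$. ∎

## 6 The Lower Bound: Proof of Theorem 1.2

It suffices to treat the hypercube. For even $n$, lift a function on $\{0,1\}^d$ to $[n]^d$ by thresholding each coordinate at $n/2$. This preserves unateness. It does not decrease the distance to unateness, as one sees by choosing a random representative of each half in each dimension.

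### 6.1 The two distributions

Let $\kappa\ge0$ be the integer with $\varepsilon\sqrt d/m\le2^{-\kappa}<2\varepsilon\sqrt d/m$. Then $\kappa\le d/2$. For a large constant $C_3\ge2$, put
$$N=\lfloor(d-\kappa)/2\rfloor,\qquad b=\lceil C_3m\rceil,\qquad w=\lceil N/b\rceil.$$
For small $\varepsilon_0$ and large $d$, we have $b\le\sqrt N$.

The first $\kappa$ coordinates are *gates*. Split the next $2N$ uniformly at random into $N$ *address* coordinates and $N$ *data* coordinates. A leftover coordinate is ignored.

Draw a uniform shift $\xi\in\{0,1\}^d$. For an input $x$, read its gates and its address $a\in\{0,1\}^N$ from $x\oplus\xi$. Read its data from $x$ as a vector $v\in\{\pm1\}^N$.

The input *passes* if all its gates equal $1$. It is *active* if it passes and its address lies in the *band* $N/2\le|a|<N/2+b$. The active inputs have measure
$$\beta=\Theta(2^{-\kappa}b/\sqrt d)=\Theta(C_3\varepsilon).$$

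Draw $2^w$ independent *terms*, each the AND of $w$ address bits chosen uniformly with replacement. *Cell $j$* consists of the active inputs that satisfy term $j$ and no other term. Give each term an independent uniform data coordinate $c_j$, and a sign $\sigma_j$ specified below. Define $f$ as follows.

- If $x$ does not pass, or $|a|<N/2$, then $f(x)=0$.
- If $x$ passes and $|a|\ge N/2+b$, then $f(x)=1$.
- If $x$ is active, then $f(x)=0$ when it satisfies no term, and $f(x)=1$ when it satisfies at least two.
- In cell $j$, $f(x)=1$ exactly when $v_{c_j}=\sigma_j$.

In $\mathcal D_{\rm yes}$, draw a uniform $s\in\{\pm1\}^N$ and set $\sigma_j=s_{c_j}$. In $\mathcal D_{\rm no}$, the signs $\sigma_j$ are independent and uniform.

Every function from $\mathcal D_{\rm yes}$ is unate. It is non-decreasing in the shifted gate and address bits, and has direction $s_c$ in data coordinate $c$.

Let $a,a'$ be addresses in the band at Hamming distance $h$. Then $|a\wedge a'|\le N/2+b-h/2$. The expected number of terms that both satisfy is therefore
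$$2^w\big(|a\wedge a'|/N\big)^w\le\exp\big(w(2b-h)/N\big)\le e^{4-h/b}.\tag{4}$$

**Lemma 6.1.** *For a suitable constant $C_3$, a function from $\mathcal D_{\rm no}$ is $\varepsilon$-far from unate with probability $1-o(1)$ as $d\to\infty$.*

*Proof.* Let $\mu_j$ be the measure of cell $j$, and let $W=\sum_j\mu_j$. Let $\nu_j\ge\mu_j$ be the measure of the active inputs that satisfy term $j$.

An address in the band satisfies a given term with probability between $2^{-w}$ and $e^42^{-w}$. It thus satisfies exactly one term with probability at least an absolute constant $c_0>0$. So $\mathbf EW\ge c_0\beta$.

Averaging (4) over two independent uniform addresses gives
$$\nu:=\mathbf E\sum_j\nu_j^2\le4^{-\kappa}e^4\Big(\frac{1+e^{-1/b}}2\Big)^N\le4^{-\kappa}e^{4-\sqrt N/4}=o(\beta^2/N).$$
Resampling term $j$ changes $W$ by at most the sum of the old and new values of $\nu_j$. By the Efron–Stein inequality, $\mathrm{Var}\,W\le2\nu$.

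Let $W_c^\sigma$ be the total measure of the cells with $(c_j,\sigma_j)=(c,\sigma)$, and put $Z=\sum_c|W_c^+-W_c^-|$. The signs are independent, so Cauchy–Schwarz gives $\mathbf EZ^2\le N\nu=o(\beta^2)$. Hence $W-Z\ge c_0\beta/2$ with probability $1-o(1)$.

If an orientation disagrees with $\sigma_j$ in coordinate $c_j$, then cell $j$ is perfectly matched by violations. So the distance to unateness is at least
$$\frac12\sum_c\min\{W_c^+,W_c^-\}=\frac{W-Z}4\ge\frac{c_0\beta}8.$$
This is at least $\varepsilon$ when $C_3$ is large enough. ∎

### 6.2 Indistinguishability

Fix a set of $q\le c_1Q/\sqrt{\log d}$ queries, where $c_1>0$ is a small constant. We show that the answer vectors under $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ are at total variation distance at most $0.1$. A tester must distinguish them with advantage $1/3-o(1)$, by Lemma 6.1. Averaging over its query sets then proves the theorem.

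Put $q'=100\beta q$ and $\rho=20b\ln d$.

**Claim 6.2.** *With probability at least $0.97$ over the split, the shift and the terms, at most $q'$ queries are active, and any two queries in the same cell differ in fewer than $\rho$ data coordinates.*

*Proof.* Each query is active with probability $\beta$. By Markov's inequality, the first assertion fails with probability at most $0.01$. Similarly, except with probability $0.01$, at most $100\cdot2^{-\kappa}q\le200d^{3/2}$ queries pass. This last event depends only on the gate part of $\xi$, which we now fix.

Consider two passing queries that differ in $h\ge\rho$ of the $2N$ address and data coordinates. By Hoeffding's inequality for sampling without replacement, their addresses differ in at least $h/4$ places, except with probability $e^{-h/8}\le d^{-5}$. In that case (4) shows that they are both active and share a term with probability at most $e^4d^{-5}$. A union bound over the $O(d^3)$ pairs finishes the proof. ∎

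Fix a split, shift and terms as in the claim. Queries outside the cells have the same answers under both distributions. At most $q'$ cells contain a query, and from now on $j$ ranges over those cells.

Let $V_j$ be the set of data coordinates on which the queries in cell $j$ are not all equal. Comparing each query with one fixed query in its cell gives $\sum_j|V_j|\le\rho q'$. Let $u^j\in\{0,\pm1\}^N$ be zero on $V_j$ and equal to the common data value elsewhere.

Define the *record* of cell $j$ to be the pair $(c_j,\sigma_j)$ if $c_j\in V_j$. Otherwise it is the single bit $\tau_j=\sigma_ju^j_{c_j}$. The records determine all remaining answers, so it suffices to compare their laws.

The records are independent under $\mathcal D_{\rm no}$, and independent given $s$ under $\mathcal D_{\rm yes}$. Given $s$, the likelihood ratio of record $j$ with respect to $\mathcal D_{\rm no}$ is
$$\mathcal L_j(s)=\begin{cases}1+\sigma_js_{c_j}&\text{if the record is }(c_j,\sigma_j),\\[2pt] 1+\tau_j\langle u^j,s\rangle/\|u^j\|^2&\text{if the record is }\tau_j.\end{cases}$$
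Under $\mathcal D_{\rm no}$, each pair $(c,\sigma)$ with $c\in V_j$ has probability $1/(2N)$, and each value of $\tau_j$ has probability $\|u^j\|^2/(2N)$. Hence
$$\mathbf E_{\rm no}[\mathcal L_j(s)\mathcal L_j(s')]=1+s^{\mathsf T}A_js',\qquad A_j=\frac1N\Big(\mathrm{diag}(\mathbf 1_{V_j})+\frac{u^j(u^j)^{\mathsf T}}{\|u^j\|^2}\Big),$$
where the last term is omitted if $u^j=0$.

Let $A=\sum_jA_j$, and let $t_c\le q'$ be the number of cells with $c\in V_j$. Then $\sum_ct_c^2\le q'\sum_j|V_j|\le\rho q'^2$. Each rank-one term inside the parentheses has Frobenius norm $1$. So, for small enough $c_1$,
$$\|A\|_F\le\frac{(\sqrt\rho+1)\,q'}N=O\Big(\frac{\varepsilon q\sqrt{m\log d}}d\Big)\le0.1.$$

Let $s,s'$ be independent uniform sign vectors, and let $G,G'$ be independent standard Gaussian vectors. Let $\zeta_1,\dots,\zeta_N$ be the eigenvalues of $A$. The $\chi^2$-divergence between the two laws of the records satisfies
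$$1+\chi^2=\mathbf E_{s,s'}\prod_j(1+s^{\mathsf T}A_js')\le\mathbf E\,e^{s^{\mathsf T}As'}\le\mathbf E\,e^{G^{\mathsf T}AG'}=\prod_{i}(1-\zeta_i^2)^{-1/2}\le e^{\|A\|_F^2}.$$
The first inequality holds because every factor is nonnegative. The second applies $\cosh z\le e^{z^2/2}$, first to $s'$ and then to $s$.

The total variation distance between the records is thus at most $\frac12\sqrt{e^{0.01}-1}<0.06$. Adding the failure probability in Claim 6.2 gives less than $0.1$. This proves Theorem 1.2. ∎

## 7 Towards a Trade-off Between Rounds and Queries

For constant $\varepsilon$ on the hypercube, one round costs $\widetilde\Theta(d^{3/4})$ queries and unrestricted adaptivity costs $\widetilde\Theta(d^{2/3})$. Our lower bound uses non-adaptivity in Claim 6.2. An adaptive tester can learn which coordinates carry data and then flip many of them without leaving a cell. We do not know the smallest number of rounds that achieves $\widetilde O(d^{2/3})$.

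We have also left a polylogarithmic gap between Theorems 1.1 and 1.2, and have proved the lower bound only for even $n$.
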